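\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem*{theoprime}{Theorem A$'$}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{coro}[proposition]{Corollary}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\Abar}{\overline{A}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\nr}{nr}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}

\title[Primes of trace zero in genus two]{Genus two curves with $p+1$ points\\ modulo infinitely many primes}
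\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
By a theorem of Elkies, every elliptic curve over~$\Q$ has exactly $p+1$ points modulo infinitely many primes~$p$.
This paper proves the same for more than $54\%$ of the genus two curves $y^2=f(x)$, with $f$ a monic integral quintic.
Over an arbitrary number field, possibly totally imaginary, it obtains a positive proportion.
These results follow from a criterion for individual curves: under an explicit condition at the bad primes, one suitable prime of trace zero forces infinitely many.
The proof applies Hilbert reciprocity to values of Borcherds products along a Hecke orbit.
The given prime takes over the role of the real place in the argument of Elkies.
\end{abstract}

\maketitle

\section{Introduction}

For every number field, this paper shows that a positive proportion of the genus two curves given by a monic quintic have Frobenius trace zero at infinitely many primes.
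For elliptic curves over a field with a real place, the infinitude of supersingular primes is due to Elkies \cite{Elk87,Elk89}.
The probabilistic model of Lang and Trotter \cite{LT76}, extended to abelian varieties in \cite{CDSS17}, suggests similar behavior in genus two.
For a curve over~$\Q$ whose Jacobian has no extra endomorphisms, the number of primes of trace zero up to~$x$ should have order $\sqrt{x}/\log x$.
These primes have density zero, so Chebotarev's theorem does not produce any.

Fix a number field~$F$, with ring of integers~$\cO_F$.
A \emph{quintic} is a monic polynomial~$f$ in $\cO_F[x]$ of degree five whose discriminant~$\Delta$ is nonzero.
Denote by~$C$ the smooth projective curve $y^2=f(x)$ and by~$A$ its Jacobian.
A place of~$F$ is \emph{exceptional} if it is archimedean, divides~$2\Delta$, or is ramified over~$\Q$.
Denote by~$S$ the finite set of exceptional places.
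At a prime~$\fp$ outside~$S$, of norm~$q$, the Frobenius endomorphism of the reduction of~$A$ has characteristic polynomial
\[
T^4-a_\fp T^3+b_\fp T^2-qa_\fp T+q^2,
\qquad\text{where } a_\fp=q+1-\#C(\F_q).
\]
Regard the Galois group of~$f$ as a subgroup of~$S_5$, and put
\[
\Sigma(f):=\{\fp\notin S : a_\fp=0 \text{ and the Frobenius at $\fp$ is a $4$-cycle}\}.
\]
The second condition means that $f$ has an irreducible quartic factor modulo~$\fp$.
The quintic~$f$ is \emph{admissible} if no decomposition group at a place of~$S$ contains a $4$-cycle.
For $F=\Q$, this holds whenever $\Delta$ is squarefree and $f$ has no irreducible quartic factor modulo~$2$ (Lemma~\ref{l:local}).

\subsection{From one prime of trace zero to infinitely many}

\begin{theoalph}\label{t:criterion}
Let $f$ be an admissible quintic with Galois group~$S_5$.
Suppose there is a prime number~$p$ such that $\Sigma(f)$ contains exactly one prime~$\fp$ above~$p$, the norm of~$\fp$ is~$p$, and $-(2p+b_\fp)$ is not a square in~$\Q_p$.
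Then $\Sigma(f)$ is infinite.
\end{theoalph}

Theorem~A$'$ in Section~\ref{s:reciprocity} weakens the last hypothesis.
By a theorem of Zarhin \cite{Zar00}, the hypothesis on the Galois group implies $\End(A_{\overline F})=\Z$.

The hypotheses can be checked by hand.
Take $F=\Q$ and $f=x^5+2x^3-x-1$, whose discriminant is $16757=13\cdot1289$.
The factorizations into irreducible polynomials
\[
f\equiv(x^2+x+1)(x^3+x^2+1) \pmod 2,
\qquad
f\equiv(x+1)(x^4-x^3-1) \pmod 3
\]
show that $f$ is admissible and has Galois group~$S_5$.
The curve has $4$ points over~$\F_3$ and $6$ points over~$\F_9$, so $a_3=0$ and $b_3=-2$.
As $-4$ is not a square in~$\Q_3$, Theorem~\ref{t:criterion} applies.

\begin{coro}
The curve $y^2=x^5+2x^3-x-1$ has exactly $p+1$ points over~$\F_p$ for infinitely many primes~$p$.
\end{coro}

\subsection{The proportion of curves covered}

Choose a $\Z$-basis of~$\cO_F$, and order quintics by the largest absolute value of a coordinate of a coefficient.
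All densities refer to this ordering.

\begin{theoalph}\label{t:density}
The admissible quintics~$f$ for which $\Sigma(f)$ is finite form a set of density zero.
The set of all admissible quintics has positive lower density, which exceeds $0.54$ if $F=\Q$.
\end{theoalph}

At a prime of~$\Sigma(f)$, the reduction of~$A$ has geometric Picard number at least~$4$, by \eqref{eq:eigenvalues} and Tate's theorem \cite{Tat66}.
This has the following consequence for K3 surfaces.

\begin{coro}
For a positive proportion of quintics, and for more than $54\%$ of them if $F=\Q$, the Kummer surface of~$A$ has geometric Picard number~$17$ and has infinitely many reductions of geometric Picard number at least~$20$.
\end{coro}

The results stop short of all genus two curves.
Admissibility is needed in Section~\ref{s:exceptional}.
The rational Weierstrass point is needed to rule out a Frobenius whose square is a scalar, for which the lattice~$L_\fp$ of Section~\ref{s:good} would have rank four.
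No lower bound for the counting function of~$\Sigma(f)$ is claimed.

\subsection{Notes and references}

The method of Elkies has been extended to points of various Shimura curves, see for example \cite{BG08,LMPT25}.
Closest to the present paper is the work of Chen \cite{Che26}, which treats Shimura curves of arbitrary genus.
Following a suggestion of Lam, Chen combines Hilbert reciprocity with the Hecke translates of the given point, as is also done here.
Those arguments take place on curves, and the sign that produces a new prime comes from a real place.
Here the moduli space has dimension three, and the sign comes from a finite place.

Arithmetic intersection theory, used in this context by Charles \cite{Cha18}, shows that an abelian surface over a number field has infinitely many reductions that are not geometrically simple \cite{SSTT22,Tay25}.
That conclusion does not force trace zero, and it is compatible with Picard number~$2$.
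Upper bounds for the number of primes with a given trace are proved in \cite{CDSS17,CW22}.

Two of the techniques below have known antecedents.
Using the finiteness of a group of Brauer classes to cancel local invariants is familiar from Harari's formal lemma \cite{Har94}.
Locating special points $p$-adically through the $p$-adic position of lattice vectors of given norm is the method of Herrero, Menares, and Rivera-Letelier \cite{HMR21} for CM elliptic curves.
Section~\ref{s:reciprocity} uses a rank two version of it for Humbert surfaces.

\subsection{Strategy and organization}

For each positive integer $m\equiv5\pmod 8$, a modular form~$\Psi_m$ cuts out the abelian surfaces with real multiplication by the order of discriminant~$m$.
A Frobenius that normalizes such an order and permutes the roots of~$f$ oddly must be a $4$-cycle of trace zero.
Section~\ref{s:preliminaries} supplies these facts.

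Let $R_\ell(m)$ be the product of the values of~$\Psi_m$ at the surfaces $(\ell,\ell)$-isogenous to~$A$.
The proof studies the Hilbert symbols $(R_\ell(m),\Delta)_v$.
Section~\ref{s:exceptional} finds two primes $\ell$ and~$\ell'$ whose symbols agree at the exceptional places, for all~$m$ at once.
Section~\ref{s:good} shows that the other symbols are trivial outside~$\Sigma(f)$.
At a prime of~$\Sigma(f)$, it expresses them through the valuations of a $p$-adic linear form on a lattice of rank two.
If $\Sigma(f)$ is finite, then $m$ can be varied so that exactly one of these valuations changes parity.
This contradicts reciprocity, as shown in Section~\ref{s:reciprocity}.
Section~\ref{s:density} deduces Theorem~\ref{t:density} by a sieve.

\section{Preliminaries}\label{s:preliminaries}

Denote by~$\cM$ the set of positive integers congruent to~$5$ modulo~$8$.
A \emph{surface} is a principally polarized abelian surface.
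A sum or product indexed by~$\pm u$ has one term for each pair $\{u,-u\}$.

\subsection{Special endomorphisms modulo 2}

For a surface~$B$ over an algebraically closed field, let $L(B)$ be the lattice of elements of $\Z+2\End(B)$ that have trace zero and are fixed by the Rosati involution.
Each $u$ in~$L(B)$ satisfies $u^2=Q(u)$, where $Q$ is a positive definite integral quadratic form, the Humbert invariant.

For a free $\Z_2$-module~$T$ of rank four with a perfect alternating pairing, define $L(T)$ and~$Q$ in the same way, using self-adjoint endomorphisms.
A computation in a symplectic basis identifies $(L(T),Q)$ with
\begin{equation}\label{eq:form}
\bigl(\Z_2^5,\ x_0^2+4(x_1x_2+x_3x_4)\bigr).
\end{equation}

The nonzero elements of~$A[2]$ correspond to the pairs of Weierstrass points of~$C$, and this identifies $\Sp(A[2])$ with~$S_6$.
The Galois group acts through the stabilizer~$S_5$ of the point at infinity, and its sign character cuts out $F(\sqrt\Delta)$.

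\begin{lemma}\label{l:mod2}
Fix a symplectic identification of $T/2T$ with~$A[2]$.
Let $g$ be a symplectic similitude of~$T$ whose reduction~$\overline g$ is an odd element of~$S_5$.
\begin{enumerate}
\item[$(i)$] If $u$ in~$L(T)$ satisfies $Q(u)\equiv5\pmod 8$ and $gug^{-1}=\pm u$, then $gug^{-1}=-u$ and $\overline g$ is a $4$-cycle.
\item[$(ii)$] If $\overline g$ is a $4$-cycle, then its fixed space in $L(T)/2L(T)$ has dimension two and contains a class on which $Q\equiv5\pmod 8$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:form}, the vectors with $Q\equiv5\pmod 8$ are those for which $x_0$ and $x_1x_2+x_3x_4$ are odd.
They form six classes in $L(T)/2L(T)$, and these classes span that space.
For such a vector~$u$, the reduction~$\beta$ of $(1+u)/2$ satisfies $\beta^2+\beta+1=0$.
The class of~$u$ and the field $\F_2[\beta]\simeq\F_4$ determine each other.

Since $\beta$ is self-adjoint, the pairing on $T/2T$ is the trace of an $\F_4$-bilinear form.
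This form is alternating, because $\langle x,\beta^2x\rangle=\langle\beta x,\beta x\rangle=0$.
So the centralizer of~$\beta$ in~$S_6$ is $\SL_2(\F_4)$.
The normalizer~$N$ of $\F_2[\beta]$ is its extension by the field automorphism, and has order~$120$.
A subgroup of index six of~$S_6$ is either a point stabilizer or conjugate to $\PGL_2(\F_5)$ acting on $\mathbb{P}^1(\F_5)$.
The group~$N$ is of the second kind, as it is transitive on the nonzero vectors of $T/2T$.

In~$(i)$, the element~$\overline g$ lies in~$N$.
It does not centralize~$\beta$, since the perfect group $\SL_2(\F_4)$ consists of even permutations.
Hence the sign is negative.
Moreover, an odd element of $\PGL_2(\F_5)$ with a fixed point is a $4$-cycle.

For~$(ii)$, the group~$S_6$ permutes the six classes as it permutes the cosets of~$N$, that is, through an outer automorphism.
Thus $\overline g$ permutes them as a $4$-cycle, these being the only odd elements of order four.
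The single linear relation among the six classes is invariant under this transitive action.
Therefore $L(T)/2L(T)$ is the quotient of the permutation module~$\F_2^6$ by $(1,\dots,1)$.
The fixed space of a $4$-cycle in this quotient has as a basis the two fixed coordinate vectors.
\end{proof}

\subsection{Equations for Humbert surfaces}

Let $B$ be a surface over an algebraically closed field of characteristic different from~$2$.
Consider its universal deformation, taken over the Witt vectors if the characteristic is positive.
For $u$ nonzero in~$L(B)$, the locus to which $u$ extends is defined by a single equation~$h_u$.
The products of the~$h_u$ over the pairs~$\pm u$ with $Q(u)=m$ are the local equations of an effective Cartier divisor~$\mathcal H_m$ on the moduli stack of surfaces over $\Z[1/2]$.
See \cite{KR00} and \cite[Proposition~4.5.8]{AGHM18}.

\begin{lemma}\label{l:Borcherds}
For every $m$ in~$\cM$, the divisor~$\mathcal H_m$ is the divisor of a Siegel modular form~$\Psi_m$ of level one and even weight that is defined over~$\Z$.
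\end{lemma}

\begin{proof}
There is a weakly holomorphic Jacobi form of weight~$0$ and index~$1$, with integer coefficients $c(4n-l^2)$, such that $c(-m)=1$ and $c(D)=0$ for every other negative~$D$.
It is obtained by triangular elimination from the products of the powers of~$j$ with the standard forms $\phi_{0,1}$ and $E_4^2E_{4,1}/\eta^{24}$.
As $m$ is not a square, $c(-l^2)=0$ for $l\neq0$.

By \cite[Theorem~2.1 and Lemma~2.2]{GN98}, it follows that $24$ divides~$c(0)$, and that the Borcherds product~$\Psi_m$ of this Jacobi form is a modular form for $\Sp_4(\Z)$ of weight $c(0)/2$ and trivial character.
By the same theorem, its divisor on the Siegel half-space is the sum, with multiplicity one, of the Humbert surfaces whose discriminant has the form $m/k^2$.
This is the pullback of~$\mathcal H_m$.

The product expansion has integer coefficients, one of which is~$1$.
By the $q$-expansion principle and the irreducibility of the fibers of the moduli stack \cite{FC90}, the form~$\Psi_m$ is defined over~$\Z$ and its divisor has no vertical component.
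Neither has~$\mathcal H_m$, because the generic surface in each characteristic has endomorphism ring~$\Z$.
So the two divisors coincide.
\end{proof}

\subsection{Lifting special endomorphisms}\label{ss:lifting}

Let $\fp$ be a prime outside~$S$, of residue characteristic~$p$.
Then $p$ is odd and $\fp$ is unramified, so $A$ extends to an abelian scheme over the ring~$W$ of Witt vectors of~$\overline\F_p$.
Denote by~$\Abar$ its special fiber and by~$\pi$ the Frobenius endomorphism at~$\fp$.
The ring $\End(\Abar)$ acts on
\[
H^1_{\mathrm{cris}}(\Abar/W)=H^1_{\mathrm{dR}}(A/W).
\]
This module carries a perfect alternating pairing, and the forms $\omega_1=dx/y$ and $\omega_2=x\,dx/y$ are a basis of its Hodge filtration.
Define the $\Q_p$-linear map
\[
\xi_\fp\colon L(\Abar)\otimes\Q_p\to W[1/p],
\qquad
\xi_\fp(u):=\langle\omega_1,u\omega_2\rangle .
\]
The Frobenius automorphism~$\sigma$ of~$W$ at~$\fp$ fixes $\omega_1$ and~$\omega_2$, so
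\begin{equation}\label{eq:Galois}
\xi_\fp(\pi u\pi^{-1})=\sigma(\xi_\fp(u)).
\end{equation}

\begin{lemma}\label{l:lifting}
An element~$u$ of~$L(\Abar)$ lifts to~$A$ modulo~$p^n$ if and only if $p^n$ divides $\xi_\fp(u)$.
If $\End(A_{\overline F})=\Z$ and $u\neq0$, then $\xi_\fp(u)\neq0$.
\end{lemma}

\begin{proof}
Since $p$ is odd, the divided powers on the ideal~$(p)$ of $W/p^n$ are nilpotent.
By the theorems of Serre--Tate and Grothendieck--Messing \cite{Mes72}, the endomorphism~$u$ lifts if and only if it preserves the Hodge filtration modulo~$p^n$.
This filtration is Lagrangian, so the condition is that all $\langle\omega_i,u\omega_j\rangle$ vanish modulo~$p^n$.
The form $\langle x,uy\rangle$ is alternating because $u$ is self-adjoint, which gives the first assertion.
If $\xi_\fp(u)=0$, then $u$ lifts to~$W$, which gives the second.
\end{proof}

\section{Hilbert symbols at the exceptional places}\label{s:exceptional}

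This section shows that the contributions of the exceptional places can be made to cancel.
Suppose that $f$ is admissible and has Galois group~$S_5$.

Let $\ell$ be an odd prime number.
For each Lagrangian subgroup~$H$ of~$A[\ell]$, the quotient $A/H$ is a surface.
Let $\omega_H$ be the $2$-form on it whose pullback to~$A$ is $\omega_1\wedge\omega_2$.
For $m$ in~$\cM$, put
\[
R_\ell(m):=\prod_H\Psi_m(A/H,\omega_H).
\]
This product is Galois invariant, and no factor vanishes because $L(A/H)=0$.
So $R_\ell(m)$ belongs to~$F^\times$.

\begin{proposition}\label{p:exceptional}
Every infinite set of primes congruent to~$1$ modulo~$4$ contains distinct primes $\ell$ and~$\ell'$ such that, for all $v$ in~$S$ and all $m$ in~$\cM$,
\[
(R_\ell(m)R_{\ell'}(m),\Delta)_v=1 .
\]
\end{proposition}

The proof interprets these symbols as values of Brauer classes.
Let $X$ be the fine moduli space of surfaces~$B$ with a symplectic isomorphism $B[4]\simeq A[4]$.
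It is a smooth and geometrically connected variety over~$F$.
Put $X_v:=X\otimes F_v$.
A rational section of the Hodge line bundle turns~$\Psi_m$ into a rational function on~$X$.
This function is well defined up to squares, since the weight is even.
Denote by~$\mathcal B_{m,v}$ the class of the quaternion algebra $(\Psi_m,\Delta)$ over the function field of~$X_v$.

\begin{lemma}\label{l:unramified}
For all $v$ in~$S$ and $m$ in~$\cM$, the class~$\mathcal B_{m,v}$ belongs to $\Br(X_v)[2]$.
\end{lemma}

\begin{proof}
By purity for the Brauer group, it is enough to show that the residue along each prime divisor~$Z$ of~$X_v$ is trivial.
Let $\kappa$ be the function field of~$Z$ and $B$ the corresponding surface over~$\kappa$.
The residue is the class of $\Delta^{e}$ in $\kappa^\times/(\kappa^\times)^2$, where $e$ is the order of~$\Psi_m$ along~$Z$.
In characteristic zero each~$h_u$ defines a smooth divisor.
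Hence $e$ is the number of pairs~$\pm u$ in $L(B_{\overline\kappa})$ with $Q(u)=m$.

Suppose that $e$ is odd and that an element~$g$ of the absolute Galois group of~$\kappa$ sends $\sqrt\Delta$ to $-\sqrt\Delta$.
Then $g$ has an orbit of odd length on these pairs.
Replacing $g$ by an odd power, assume that it fixes a pair.
On $B[2]\simeq A[2]$, it acts as an odd element of the decomposition group at~$v$.
By Lemma~\ref{l:mod2}$(i)$ this element is a $4$-cycle, contrary to admissibility.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:exceptional}]
The group $\Br(X_v)[2]$ is a quotient of $H^2(X_v,\mu_2)$.
The latter is finite, by the Hochschild--Serre spectral sequence and the finiteness of geometric \'etale cohomology and of the Galois cohomology of local fields.

Let $\ell\equiv1\pmod 4$.
Each isogeny $A\to A/H$ induces a symplectic isomorphism on the $4$-torsion.
So the finite \'etale $F$-scheme~$Z_\ell$ of Lagrangian subgroups of~$A[\ell]$ maps to~$X$.
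Pullback to $Z_\ell\otimes F_v$, followed by corestriction to~$F_v$, defines a character
\[
\chi_{\ell,v}\colon\Br(X_v)[2]\to\Br(F_v)[2]\subseteq\{\pm1\}.
\]
By Lemma~\ref{l:unramified} and the projection formula, $\chi_{\ell,v}(\mathcal B_{m,v})=(R_\ell(m),\Delta)_v$ for every~$m$.
There are only finitely many possibilities for the family $(\chi_{\ell,v})_{v\in S}$.
Any two primes with the same family have the required property.
\end{proof}

\section{Hilbert symbols at the remaining primes}\label{s:good}

This section computes $(R_\ell(m),\Delta)_\fp$ for a prime~$\fp$ outside~$S$, with the notation of Section~\ref{ss:lifting}.
The symbol equals~$1$ if the Frobenius at~$\fp$ is an even permutation, and $(-1)^{\ord_\fp R_\ell(m)}$ if it is odd.
Put
\[
L_\fp:=\{u\in L(\Abar):\pi u=-u\pi\}.
\]

\subsection{A parity formula}

\begin{proposition}\label{p:parity}
Suppose that $f$ has Galois group~$S_5$ and that the Frobenius at~$\fp$ is odd.
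Let $m$ be in~$\cM$ and let $\ell$ be a prime number not dividing~$2pm$.
If $\fp$ is outside~$\Sigma(f)$, then $\ord_\fp R_\ell(m)$ is even.
If $\fp$ is in~$\Sigma(f)$, then
\begin{equation}\label{eq:parity}
\ord_\fp R_\ell(m)\equiv
\sum_{\substack{\pm w\in L_\fp\smallsetminus\ell L_\fp\\ Q(w)=m\ell^2}}\ord_p\xi_\fp(w)\pmod 2 .
\end{equation}
\end{proposition}

\begin{proof}
Each isogeny $A\to A/H$ is defined over~$W$.
It identifies the de Rham cohomology groups and their Hodge filtrations, and it identifies $L(\Abar/H)$ with a lattice in $L(\Abar)[1/\ell]$.
Lemmas~\ref{l:Borcherds} and~\ref{l:lifting} therefore give
\[
\ord_\fp R_\ell(m)=\sum_{\substack{\pm u\in L(\Abar)[1/\ell]\\ Q(u)=m}}n(u)\ord_p\xi_\fp(u),
\]
where $n(u)$ is the number of~$H$ such that $u$ is an endomorphism of $\Abar/H$.

To compute~$n(u)$, let $T_\ell$ be the $\ell$-adic Tate module of~$\Abar$.
The Tate module of $\Abar/H$ is the lattice between $T_\ell$ and $\ell^{-1}T_\ell$ corresponding to~$H$.
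So $n(u)=0$ unless $\ell u$ belongs to~$L(\Abar)$.

If $u$ belongs to~$L(\Abar)$, then $n(u)$ counts the Lagrangian subgroups stable under~$u$.
When $m$ is a square modulo~$\ell$, these are the sums of one line in each of the two eigenplanes of~$u$.
Otherwise they are the lines over $\F_\ell[u]\simeq\F_{\ell^2}$.
Thus $n(u)$ is $(\ell+1)^2$ or $\ell^2+1$, which is even.

If $u=w/\ell$ with $w$ in $L(\Abar)\smallsetminus\ell L(\Abar)$, then the reduction of~$w$ modulo~$\ell$ is nonzero and has square zero.
Its rank is even, because $\langle x,wy\rangle$ is alternating.
So its image is a Lagrangian plane.
A lattice that contains~$T_\ell$ and is stable under~$u$ contains $T_\ell+uT_\ell$, and this last lattice is stable because $u^2=m$.
Thus $n(u)=1$.

This proves \eqref{eq:parity} with $L(\Abar)$ in place of~$L_\fp$.
Conjugation by~$\pi$ permutes the pairs~$\pm w$ in that sum, and preserves the summands by \eqref{eq:Galois}.
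Orbits of even length can be discarded.

Consider an orbit of odd length~$k$.
Lemma~\ref{l:mod2}$(i)$ shows that $\pi^kw\pi^{-k}=-w$ and that $\pi^k$ acts on~$A[2]$ as a $4$-cycle.
Hence $\pi$ acts as a $4$-cycle too.
In particular, $\pi$ is unipotent modulo~$2$.
The eigenvalues of conjugation by~$\pi$ on $\End(\Abar)\otimes\Q$ are then roots of unity congruent to~$1$ modulo a prime above~$2$.
So the finite order of this conjugation is a power of~$2$, and $k=1$.
It follows that $w$ belongs to~$L_\fp$.
Since $w\pi w^{-1}=-\pi$, the trace of~$\pi$ is zero and $\fp$ belongs to~$\Sigma(f)$.
Both assertions follow.
\end{proof}

\subsection{The plane attached to a prime of trace zero}

\begin{proposition}\label{p:plane}
For every quintic~$f$ and every $\fp$ in~$\Sigma(f)$, of norm~$q$, the following hold.
\begin{enumerate}
\item[$(i)$] The inequality $|b_\fp|<2q$ holds.
The space $L_\fp\otimes\Q$ has dimension one over the imaginary quadratic field $K_\fp:=\Q\bigl(\sqrt{-(2q+b_\fp)}\bigr)$, and $Q(zu)=\nr(z)Q(u)$ for $z$ in~$K_\fp$, where $\nr$ is the norm.
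\item[$(ii)$] The form~$Q$ represents an element of~$\cM$ on~$L_\fp$.
\item[$(iii)$] If $q=p$, then $\xi_\fp(L_\fp\otimes\Q_p)$ has dimension at most one over~$\Q_p$.
\end{enumerate}
\end{proposition}

\begin{proof}
If $|b_\fp|=2q$, then $\pi^2=\pm q$ because $\pi$ is semisimple.
This is impossible, as $\pi$ has order four on~$A[2]$.
So the eigenvalues of~$\pi$ are $\pm\alpha$ and $\pm\overline\alpha$, with $\alpha^2$ not real.
Let $T$ be the $2$-adic Tate module.
Conjugation by~$\pi$ on $L(T)\otimes\Q_2$ has eigenvalues
\begin{equation}\label{eq:eigenvalues}
1,\quad -1,\quad -1,\quad -\alpha^2/q,\quad -\overline\alpha^2/q .
\end{equation}
By Tate's theorem over~$\F_{q^2}$, the module $L_\fp\otimes\Z_2$ consists of all the elements of~$L(T)$ that anticommute with~$\pi$.
Hence it is saturated in~$L(T)$ and has rank two.

The element $\delta:=\pi-q\pi^{-1}$ is skew-adjoint, anticommutes with~$L_\fp$, and satisfies $\delta^2=-(2q+b_\fp)$.
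So left multiplication by~$\delta$ preserves $L_\fp\otimes\Q$, and $(zu)^2=z\overline zu^2$ for $z$ in~$\Q(\delta)$.
This proves~$(i)$.

The image of~$L_\fp$ in $L(T)/2L(T)$ is a plane fixed pointwise by~$\pi$, so Lemma~\ref{l:mod2}$(ii)$ gives~$(ii)$.
By \eqref{eq:Galois}, the values of~$\xi_\fp$ on $L_\fp\otimes\Q_p$ satisfy $\sigma(x)=-x$.
If $q=p$, these solutions form a line over~$\Q_p$, which gives~$(iii)$.
\end{proof}

\section{Producing primes of trace zero}\label{s:reciprocity}

This section proves a stronger form of Theorem~\ref{t:criterion}.
A prime~$\fp$ in~$\Sigma(f)$ is \emph{regular} if its norm is a prime number~$p$, it is the only element of~$\Sigma(f)$ above~$p$, and
\begin{equation}\label{eq:regular}
\xi_\fp\text{ vanishes at no nonzero isotropic vector of }L_\fp\otimes\Q_p .
\end{equation}
If $-(2p+b_\fp)$ is not a square in~$\Q_p$, then there is no such vector, by Proposition~\ref{p:plane}$(i)$.
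So Theorem~\ref{t:criterion} is a special case of the next result.

\begin{theoprime}
Let $f$ be an admissible quintic with Galois group~$S_5$.
If $\Sigma(f)$ contains a regular prime, then $\Sigma(f)$ is infinite.
\end{theoprime}

\begin{proof}
Suppose that $\Sigma(f)$ is finite, and let $\fp_0$ be a regular prime, of norm~$p_0$.
Put $K:=K_{\fp_0}$, and let $\Sigma_K$ be the set of~$\fp$ in~$\Sigma(f)$ with $K_\fp=K$.
Choose an order~$\cO$ of~$K$ that preserves~$L_\fp$ for every $\fp$ in~$\Sigma_K$, and put $U:=(\cO\otimes\Z_{p_0})^\times$.

By Lemma~\ref{l:lifting} and Proposition~\ref{p:plane}$(iii)$, the kernel of~$\xi_{\fp_0}$ on $L_{\fp_0}\otimes\Q_{p_0}$ is a line~$\Lambda$, and
\begin{equation}\label{eq:irrational}
\Lambda\cap(L_{\fp_0}\otimes\Q)=\{0\}.
\end{equation}
Choose a nonzero~$\eta$ in $\Lambda\cap(L_{\fp_0}\otimes\Z_{p_0})$.
By \eqref{eq:regular} it is not isotropic, so $U\eta$ is open in $L_{\fp_0}\otimes\Z_{p_0}$.

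\smallskip
\emph{Step 1. Choice of a base discriminant.}
For each $\fp$ in $\Sigma(f)\smallsetminus\Sigma_K$, choose a prime number~$r_\fp$ that is split in~$K$ and inert in~$K_\fp$.
Take these primes distinct, and prime to~$2p_0$ and to the discriminants of the lattices attached to~$\Sigma(f)$.
Then every nonzero value of~$Q$ on~$L_\fp$ has even valuation at~$r_\fp$, while $L_{\fp_0}\otimes\Z_{r_\fp}$ is a hyperbolic plane.
By Proposition~\ref{p:plane}$(ii)$ and the Chinese remainder theorem, there is $u_0$ in $L_{\fp_0}\cap U\eta$ such that $m_0:=Q(u_0)$ belongs to~$\cM$ and is divisible exactly once by each~$r_\fp$.

\smallskip
\emph{Step 2. Choice of the Hecke primes.}
Call a prime number~$s$ \emph{auxiliary} if it is the norm of an element of~$\cO$ and is prime to~$2m_0$, to the discriminant of~$\cO$, and to every $\fp$ in~$\Sigma(f)$ and the discriminant of~$L_\fp$.
For such an~$s$ and for $\fp$ in~$\Sigma_K$, there are identifications
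\begin{equation}\label{eq:split}
\cO\otimes\Z_s\simeq\Z_s^2,\qquad L_\fp\otimes\Z_s\simeq\Z_s^2,
\end{equation}
under which the action is coordinatewise and $Q$ is a unit times the product of the coordinates.

By Chebotarev's theorem, infinitely many primes split completely in both $F(\sqrt{-1},\sqrt\Delta)$ and the ring class field of~$\cO$.
All but finitely many of them are auxiliary.
Among these, choose $\ell=\nr(\lambda)$ and $\ell'=\nr(\lambda')$ as in Proposition~\ref{p:exceptional}, with $\lambda$ and~$\lambda'$ in~$\cO$.
Put
\[
M:=\{\lambda^2,\ \overline{\lambda}{}^2,\ \lambda'^2,\ \overline{\lambda'}{}^2\}.
\]

\smallskip
\emph{Step 3. The reciprocity law.}
Let $\nu$ in $1+8\cO$ be such that $n:=\nr(\nu)$ is an auxiliary prime different from $\ell$ and~$\ell'$.
Then $m:=m_0n$ belongs to~$\cM$.
Consider the product formula
\[
\prod_v(R_\ell(m)R_{\ell'}(m),\Delta)_v=1 .
\]
The factors at~$S$ are trivial by the choice of $\ell$ and~$\ell'$.
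So are those at the primes with even Frobenius, which include all remaining primes above~$\ell\ell'$.
Proposition~\ref{p:parity} applies to the others, and shows that only the primes of~$\Sigma(f)$ can contribute.
For $\fp$ in $\Sigma(f)\smallsetminus\Sigma_K$, the sum \eqref{eq:parity} is empty by Step~1.

Let $\fp$ be in~$\Sigma_K$.
By \eqref{eq:split} at $n$ and at~$\ell$, each vector~$w$ in \eqref{eq:parity} is uniquely a product~$\rho\mu u$, with $\rho$ in $\{\nu,\overline\nu\}$, with $\mu$ in $\{\lambda^2,\overline\lambda{}^2\}$, and with $u$ in~$L_\fp$ satisfying $Q(u)=m_0$.
All such products occur, and the same holds for~$\ell'$.
Consequently, the integer
\begin{equation}\label{eq:sum}
G(\nu):=\sum_{\fp\in\Sigma_K}\ \sum_{\substack{\pm u\in L_\fp\\ Q(u)=m_0}}\ \sum_{\mu\in M}
\bigl(\ord_\fp\xi_\fp(\nu\mu u)+\ord_\fp\xi_\fp(\overline\nu\mu u)\bigr)
\end{equation}
is even.
Here $\ord_\fp$ also denotes the valuation of the Witt ring at~$\fp$.
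The index set of this sum is finite and does not depend on~$\nu$.

\smallskip
\emph{Step 4. Isolating one term.}
Since $u_0$ lies in~$U\eta$ and $\lambda$ lies in~$U$, there is $\nu_0$ in~$U$ such that $\nu_0\lambda^2u_0$ spans~$\Lambda$.
Let $\mu$ be in~$M$, and let $u$ in~$L_{\fp_0}$ satisfy $Q(u)=m_0$.
The claim is that $\nu_0\mu u$ lies in~$\Lambda$ only if $\mu=\lambda^2$ and $u=\pm u_0$, and that $\overline\nu_0\mu u$ never lies in~$\Lambda$.

If $\nu_0\mu u$ lies in~$\Lambda$, then the rational vectors $\mu u$ and $\lambda^2u_0$ are proportional.
In the coordinates \eqref{eq:split} at~$\ell$, both $u$ and~$u_0$ have unit entries.
The difference of the valuations of the two entries of~$\mu$ is~$0$ for $\lambda'^2$ and its conjugate, and takes the two values~$\pm2$ for $\lambda^2$ and its conjugate.
Hence $\mu=\lambda^2$, and then $u=\pm u_0$ because $Q(u)=Q(u_0)$.

If $\overline\nu_0\mu u$ lies in~$\Lambda$, write $\overline\nu_0\mu u=c\,\nu_0\lambda^2u_0$ with $c$ in~$\Q_{p_0}$.
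Applying~$Q$ gives $c^2=\nr(\mu)/\ell^2$, so $c$ is $\pm1$ or $\pm\ell'/\ell$.
Thus $\overline\nu_0/\nu_0$ is an element of~$K$ of norm one.
By Hilbert's Theorem~90, it equals $\overline z/z$ for some $z$ in~$K^\times$.
Then $\nu_0/z$ belongs to~$\Q_{p_0}$, and $z\lambda^2u_0$ lies in~$\Lambda$.
This contradicts \eqref{eq:irrational} and proves the claim.

\smallskip
\emph{Step 5. Changing the parity.}
By Step~4, there is a neighborhood~$V$ of~$\nu_0$ in~$U$ on which all the terms of \eqref{eq:sum} at~$\fp_0$ are constant, except $\ord_{\fp_0}\xi_{\fp_0}(\nu\lambda^2u_0)$.
The linear form $\nu\mapsto\xi_{\fp_0}(\nu\lambda^2u_0)$ is nonzero and vanishes at~$\nu_0$.
So $V$ contains nonempty open sets $V_0$ and~$V_1$ on which this last term is even and odd, respectively.

Every other $\fp$ in~$\Sigma_K$ has residue characteristic~$p$ different from~$p_0$.
The numbers $\xi_\fp(\mu u)$ are nonzero by Lemma~\ref{l:lifting}.
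So the terms at~$\fp$ are constant for $\nu$ in a $p$-adic neighborhood of~$1$.

Every ray class of~$K$ contains infinitely many prime ideals of prime norm.
Hence, for $i=0$ and $i=1$, there is $\nu^{(i)}$ as in Step~3 that lies in~$V_i$ and in each of these neighborhoods of~$1$.
The integers $G(\nu^{(0)})$ and $G(\nu^{(1)})$ then have different parities, contrary to Step~3.
\end{proof}

\section{Counting quintics}\label{s:density}

This section proves Theorem~\ref{t:density}.
The first lemma controls admissibility, and the second supplies regular primes.

For a prime~$\fq$ of~$F$, of norm~$q$, let $Y_\fq$ be the set of polynomials $(x-a)g^2$ over~$\F_q$ in which $g$ is monic, quadratic, and either irreducible or a square.
It has $q^2(q+1)/2$ elements.

\begin{lemma}\label{l:local}
If a decomposition group of the quintic~$f$ at~$\fq$ contains a $4$-cycle, then one of the following holds.
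\begin{enumerate}
\item[$(i)$] The reduction of~$f$ has an irreducible quartic factor, and $\fq\nmid\Delta$.
\item[$(ii)$] The reduction of~$f$ belongs to~$Y_\fq$, and $\fq^2\mid\Delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over~$F_\fq$, the polynomial~$f$ has an irreducible factor of degree $4$ or~$5$.
By Hensel's lemma, the reduction of this factor is a power of an irreducible polynomial.
It is not an irreducible quintic, for then the decomposition group would have order five.
If it is an irreducible quartic, then $(i)$ holds.
In the other cases the reduction of~$f$ belongs to~$Y_\fq$.
It then shares a quadratic factor with its derivative, so the Sylvester matrix has corank at least two modulo~$\fq$.
\end{proof}

\begin{lemma}\label{l:many}
Let $\fp$ be an unramified prime of~$F$ whose norm is a prime number $p\ge5$.
Among the monic polynomials of degree five modulo~$\fp^2$, a proportion at least
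\[
\frac{(p-1)(p^2-1)}{8p^4}\Bigl(1-\frac2p\Bigr)
\]
have the following property: for every quintic~$f$ in that class, $\fp$ belongs to~$\Sigma(f)$ and satisfies \eqref{eq:regular}.
\end{lemma}

\begin{proof}
Choose a nonsquare~$\epsilon$ in~$\F_p$, and one of the $(p^2-1)/2$ elements~$s$ of~$\F_{p^2}$ such that $s^2-4\epsilon$ is a nonsquare in~$\F_{p^2}$.
Then $s$ is outside~$\F_p$, and
\[
h(x):=x(x^2-sx+\epsilon)(x^2-s^px+\epsilon)
\]
is the product of~$x$ and an irreducible quartic over~$\F_p$.
The identity $h(\epsilon/x)=\epsilon^3x^{-6}h(x)$ shows that the Legendre symbols of the values of~$h$ add up to zero.
So $y^2=h(x)$ has $p+1$ points.
Each~$h$ arises from exactly two pairs $(\epsilon,s)$.
Translating~$x$ gives $p(p-1)(p^2-1)/8$ distinct classes modulo~$\fp$ for which $\fp$ belongs to~$\Sigma(f)$.

Fix one of these classes.
It remains to prove that \eqref{eq:regular} holds on a proportion at least $1-2/p$ of its lifts modulo~$\fp^2$.
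There is nothing to prove unless $p$ splits in~$K_\fp$.
In that case $p\nmid b_\fp$, since $0<2p+b_\fp<p^2$.
So $\Abar$ is ordinary.

Let $\eta$ be a primitive vector on one of the two isotropic lines of $L_\fp\otimes\Z_p$.
As $\eta$ is primitive, it acts nontrivially on $H^1_{\mathrm{dR}}(\Abar)$.
This space is the direct sum of $H^0(\Abar,\Omega^1)$ and the unit root subspace.
The two summands are stable under~$\eta$ and dual to each other.
Since $\eta$ is self-adjoint, it is nonzero on $H^0(\Abar,\Omega^1)$, and since $\eta^2=0$, it is not a scalar there.

By Grothendieck--Messing theory, the lifts of the surface from~$\F_p$ to $\Z/p^2$ form a torsor under the symmetric bilinear forms~$\gamma$ on the $\F_p$-span of $\omega_1$ and~$\omega_2$.
Translation by~$\gamma$ changes $\xi_\fp(\eta)$ modulo~$p^2$ by
\[
p\bigl(\gamma(\omega_1,\eta\omega_2)-\gamma(\omega_2,\eta\omega_1)\bigr).
\]
This is a nonzero linear function of~$\gamma$, because $\eta$ is not a scalar.
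So $p^2$ divides $\xi_\fp(\eta)$ for a proportion at most~$1/p$ of the lifts.
In odd characteristic, the map from separable monic quintics to the moduli stack of surfaces is smooth.
Hence each lift of the surface comes from equally many lifts of the polynomial.
Applying this to both isotropic lines completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:density}]
Let $p\ge5$ be a prime number that splits completely in~$F$.
At one prime above~$p$, impose the condition of Lemma~\ref{l:many}.
At each of the others, require that $f$ have no irreducible quartic factor, a condition of density at least~$3/4$.
These congruences modulo~$p^2$ ensure that $\Sigma(f)$ contains a regular prime.
They have density at least~$c/p$, where $c>0$ depends only on~$F$.

The conditions for different~$p$ are independent, and the sum of~$1/p$ over the completely split primes diverges.
So the quintics without a regular prime have density zero.
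By Hilbert's irreducibility theorem, so do the quintics whose Galois group is not~$S_5$.
The first assertion now follows from Theorem~A$'$.

For the second, consider the following local conditions.
At every prime~$\fq$, the reduction of~$f$ is outside~$Y_\fq$.
If $\fq$ divides~$2$ or is ramified over~$\Q$, then in addition the reduction has no irreducible quartic factor.
By Lemma~\ref{l:local}, these conditions imply that $f$ is admissible.
Each has positive density, because an irreducible reduction satisfies it.
For all but finitely many~$\fq$, the density is $1-(q+1)/(2q^3)$.

The sets~$Y_\fq$ lie in the reductions of a fixed closed subscheme of codimension two, namely that of the polynomials $(x-a)g^2$.
By Ekedahl's sieve \cite{Eke91}, the quintics satisfying all the conditions have density equal to the product of the local densities.
This product converges to a positive number.

If $F=\Q$, the condition at~$2$ excludes $6+6$ of the $32$ classes.
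The product is then
\[
\frac58\prod_{q\text{ odd prime}}\Bigl(1-\frac{q+1}{2q^3}\Bigr)
\ \ge\ \frac58\Bigl(1-\frac12\sum_{q\text{ odd prime}}\bigl(q^{-2}+q^{-3}\bigr)\Bigr).
\]
The sums of $q^{-2}$ and of $q^{-3}$ over the odd primes are less than $0.203$ and $0.050$, respectively.
So the right side exceeds $0.54$.
\end{proof}

\end{document}
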